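\documentclass[11pt,oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Sums of squares without real poles]{Sums of squares without real poles: Pfister's bound for regular functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pfister proved that a nonnegative real polynomial in $n$ variables is a sum of $2^{n}$ squares of rational functions, with no information on their poles. When real poles are forbidden, the best known bound for strictly positive polynomials, due to Mah\'e, is about twice as large. We show that Pfister's bound itself holds: on every real algebraic variety of dimension $n$, every positive regular function is a sum of $2^{n}$ squares of regular functions. On a nonsingular variety, every nonnegative regular function is a sum of $2^{n}$ squares of rational functions whose real poles lie in its zero set and have codimension at least three, which is the best possible codimension.
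\end{abstract}
\maketitle

\section*{Introduction}

A \emph{regular function} on a real algebraic set $X$ is a quotient of two polynomials whose denominator has no zero on $X$. By Artin's solution of Hilbert's seventeenth problem \cite{Ar27}, every nonnegative polynomial $f\in\mathbb{R}[x_{1},\ldots,x_{n}]$ satisfies a polynomial identity
\[
h^{2}f=p_{1}^{2}+\cdots+p_{N}^{2},\qquad h\neq0,
\]
but the functions $p_{i}/h$ need not be regular on $\mathbb{R}^{n}$. The quality of such an identity is measured by the number $N$ of squares and by the size of the real zero set of $h$.

Each of these two aspects is the subject of classical theorems. Pfister \cite{Pf67} proved that one can take $N=2^{n}$, a bound which is attained for $n=2$ \cite{CEP71}. The Positivstellensatz \cite{St74} gives a denominator $h$ which vanishes only where $f$ does, and Delzell \cite{De80} showed that the zeros of $h$ can be confined to a set of codimension at least three. Zeros in codimension three are unavoidable in general (see Example \ref{ex:Motzkin}, and \cite{Be22} for recent results). The methods behind these theorems do not combine well. Pfister's argument takes place in the function field and gives no control on $h$, whereas poles are removed by adding up identities with different denominators, which multiplies the number of squares.

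The problem of controlling both aspects at once was taken up by Mah\'e \cite{Ma90}. He proved that a positive regular function on a real algebraic variety of dimension $d$ is a sum of $2^{d+1}+O(d)$ squares of regular functions. On nonsingular surfaces, nonnegative regular functions are also sums of squares \cite{Sc06}, and Banecki and Kowalczyk \cite{BK24} showed that $4$ squares suffice on the plane and $12$ on every nonsingular rational surface. To our knowledge, it has remained open whether Pfister's bound survives when real poles are forbidden, even for strictly positive polynomials in three variables.

In this paper we prove that it does. \emph{Every positive regular function on a real algebraic variety of dimension $d$ is a sum of $2^{d}$ squares of regular functions} (Corollary \ref{cor:positive}). The variety may be singular and noncompact, and the ground field may be any real closed field. This follows from a local-global principle which is independent of Pfister's bound: if $N$ is a power of two with $3N>4d$, an invertible regular function is a sum of $N$ squares as soon as it is so in every residue field (Theorem \ref{thm:units}). For an arbitrary number of squares, removing the poles of a representation of a positive regular function on a nonsingular variety costs fewer than $8d/3$ additional squares (Corollary \ref{cor:length}).

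In a second step we allow zeros. \emph{On a nonsingular variety of dimension $d$, every nonnegative regular function is a sum of $2^{d}$ squares of rational functions whose real poles lie in its zero set and have codimension at least three in the variety} (Corollary \ref{cor:nonneg}). Thus a single identity achieves the conclusions of Pfister, of the Positivstellensatz and of Delzell. In particular, $4$ squares of regular functions suffice on every nonsingular surface, rational or not.

To represent a positive function $f$, we first solve an equation $|v|^{2}=f|w|^{2}$ in nowhere vanishing vectors $v,w$ with slightly fewer than $N$ coordinates. The corresponding quadratic form has large Witt index at every prime, so that solutions along the strata of the variety can be glued. This step combines the stable range techniques for orthogonal groups of Roy and Bass \cite{Ro68,Ba73} with approximation by unipotent elements, as in Harder's work on Dedekind rings \cite{Ha67}. The spare coordinates then allow us to run Pfister's construction of multiplicative identities without ever dividing by a function with a real zero. The passage to nonnegative functions uses reflexive lattices, in the manner of the purity theorem in dimension two of Colliot-Th\'el\`ene and Sansuc \cite{CTS79}.

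We do not address the optimality of the bound $2^{d}$ for rational functions. Any improvement of it would carry over to positive regular functions through Corollary \ref{cor:length}. We do not know whether the additive loss in that corollary is necessary (Question \ref{qu:exact}).

\tableofcontents

\section{Preliminaries}

Rings are commutative and $2$ is invertible in them. The residue field of a prime ideal $\fp$ is denoted by $\kappa(\fp)$, and $\fp$ is called \emph{real} if $\kappa(\fp)$ is formally real. An element of a finitely generated projective module $V$ is \emph{unimodular} if it is nonzero in every $V\otimes\kappa(\fp)$, or equivalently if some linear form takes the value $1$ on it. For $v\in A^{m}$ we write $|v|^{2}=\sum v_{i}^{2}$.

\subsection{Rings with bounded inversion}

\begin{defn}
A ring $A$ has \emph{bounded inversion} if all elements of the form $1+\sum a_{i}^{2}$, $a_{i}\in A$, are invertible.
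\end{defn}

Such a ring is a $\mathbb{Q}$-algebra whose maximal ideals are all real. Consequently, a vector $v\in A^{m}$ is unimodular if and only if $|v|^{2}$ is a unit. For any ring $B$, the localization $B_{r}$ of $B$ at the set of elements $1+\sum b_{i}^{2}$ has bounded inversion.

Throughout, $R$ is a real closed field and a \emph{real algebraic variety} is an affine real algebraic variety over $R$ in the sense of \cite{BCR}, that is, one isomorphic to an algebraic subset of some $R^{n}$. This includes all Zariski locally closed subsets of $\mathbb{P}^{n}(R)$. If $X\subset R^{n}$ is an algebraic set of dimension $d$, its ring of regular functions is $\Reg(X)=R[X]_{r}$ \cite[\S4.4]{BCR}. It is a Noetherian ring of dimension $d$ with bounded inversion, and its maximal ideals are the points of $X$. It is a regular domain when $X$ is irreducible and nonsingular.

\subsection{Multipliers}

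We write $N\langle a\rangle$ for the quadratic form $a(x_{1}^{2}+\cdots+x_{N}^{2})$.

\begin{notation}
We let $G_{N}(A)$ be the set of units $a\in A$ such that $N\langle a\rangle\simeq N\langle1\rangle$, that is, such that ${}^{t}T\,T=aI_{N}$ for some $T\in\mathrm{GL}_{N}(A)$. It is a subgroup of $A^{\times}$, and its elements are sums of $N$ squares.
\end{notation}

For $N\in\{1,2,4,8\}$, the group $G_{N}(A)$ contains every unit which is a sum of $N$ squares, by the multiplicativity of the norm of complex numbers, quaternions and octonions. Over fields we use the following two theorems of Pfister, see \cite{Pf67} and \cite[Chapters X and XI]{Lam}.

\begin{thm}\label{thm:Pfister}
Let $K$ be a field of characteristic different from $2$.

1) If $N$ is a power of two, every nonzero sum of $N$ squares in $K$ belongs to $G_{N}(K)$.

2) If $K$ has transcendence degree at most $d$ over a real closed field, every sum of squares in $K$ is a sum of $2^{d}$ squares.
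\end{thm}

The inductive step in the proof of 1) remains valid over a ring, provided that all the elements involved are units.

\begin{lem}\label{lem:doubling}
If $a,b\in G_{N}(A)$ and $a+b$ is a unit, then $a+b\in G_{2N}(A)$.
\end{lem}
\begin{proof}
The vectors $(1,1)$ and $(b,-a)$ form an orthogonal basis of $A^{2}$ for the form $\langle a\rangle\perp\langle b\rangle$, which is therefore isometric to $\langle a+b\rangle\perp\langle ab(a+b)\rangle$. Since $a$, $b$ and $ab$ belong to $G_{N}(A)$, we get
\[
2N\langle1\rangle\simeq N\langle a\rangle\perp N\langle b\rangle\simeq N\langle a+b\rangle\perp N\langle ab(a+b)\rangle\simeq2N\langle a+b\rangle.\qedhere
\]
\end{proof}

\subsection{Specialization and prime avoidance}

We recall two standard facts with their proofs.

\begin{lem}\label{lem:special}
Let $O$ be a regular local ring. If a unit $u\in O$ is a sum of $\ell$ squares in the fraction field of $O$, then its class is a sum of $\ell$ squares in the residue field.
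\end{lem}
\begin{proof}
Suppose first that $O$ is a discrete valuation ring. After scaling, we have $uw^{2}=\sum_{i=1}^{\ell}v_{i}^{2}$ with $w,v_{i}\in O$ not all in the maximal ideal. If $w$ is a unit we are done. Otherwise $\ell\langle1\rangle$ is isotropic over the residue field, hence represents all its elements. In general, let $t$ be a member of a regular system of parameters. The first case applied to $O_{(t)}$ shows that the hypothesis is inherited by the regular local ring $O/(t)$, and we conclude by induction on the dimension.
\end{proof}

\begin{lem}\label{lem:avoid}
Let $B$ be a Noetherian ring and let $c,x_{1},\ldots,x_{r}\in B$, where $r>\dim B$. Then there exist $t_{1},\ldots,t_{r}\in B$ such that every prime containing all the $x_{i}+t_{i}c$ contains $c$.
\end{lem}
\begin{proof}
We choose the $t_{i}$ successively so that every prime containing $J_{i}=(x_{1}+t_{1}c,\ldots,x_{i}+t_{i}c)$ but not $c$ has height at least $i$. This holds for $J_{0}=0$. Given $J_{i}$, consider the primes minimal over $J_{i}$ which do not contain $c$. They are finitely many and pairwise incomparable. So we can choose $t_{i+1}$ lying in exactly those of them which do not contain $x_{i+1}$. Then $x_{i+1}+t_{i+1}c$ lies in none of them, and $J_{i+1}$ has the required property. The lemma follows for $i=r$.
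\end{proof}

\section{Isotropic vectors over Noetherian rings}

This section is devoted to the following existence criterion.

\begin{prop}\label{prop:isotropic}
Let $A$ be a Noetherian ring of dimension at most $d$ and let $q$ be a quadratic form on $A^{n}$ with invertible discriminant. Suppose that $q$ has Witt index at least $d+1$ over $\kappa(\fp)$ for every prime $\fp$. Then there exists a unimodular vector $x\in A^{n}$ with $q(x)=0$.
\end{prop}

\subsection{Eichler transformations}

Let $q$ be a quadratic form with invertible discriminant on $V=B^{n}$, and let $b(x,y)=q(x+y)-q(x)-q(y)$. If $q(u)=0$ and $b(u,y)=0$, the formula
\[
E_{u,y}(x)=x+b(x,u)\,y-b(x,y)\,u-q(y)\,b(x,u)\,u
\]
defines an isometry of $V$, with inverse $E_{u,-y}$. Suppose given an orthogonal decomposition
\[
V=V_{0}\perp H_{1}\perp\cdots\perp H_{k},
\]
where $H_{i}$ has a basis $(e_{i},e_{i}')$ with $q(e_{i})=q(e_{i}')=0$ and $b(e_{i},e_{i}')=1$. We call \emph{elementary} the isometries $E_{u,y}$ with $u\in\{e_{i},e_{i}'\}$ and $y\in H_{i}^{\perp}$ for some $i$. The next lemma is a version of a classical transitivity theorem \cite{Ro68,Ba73}. We include a proof because the exact range matters.

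\begin{lem}\label{lem:transitive}
Suppose that $B$ is Noetherian and that $k\geq\dim B+2$. Then every unimodular $x\in V$ with $q(x)=0$ is the image of $e_{1}$ under a product of elementary isometries.
\end{lem}
\begin{proof}
Write $x=z+\sum(a_{i}e_{i}+a_{i}'e_{i}')$ with $z\in V_{0}$. Let $\mathfrak{a}=(a_{1},\ldots,a_{k})$ and $I_{j}=(a_{1}',\ldots,a_{j}')$, with $I_{0}=0$. We modify $x$ by elementary isometries in three steps. The first two leave all the $a_{i}'$ unchanged.

1) \emph{We may assume that $\mathfrak{a}+I_{k}=B$.} Since $x$ is unimodular and $b$ is nondegenerate, there exists $y_{0}\in V_{0}$ such that $c=b(z,y_{0})$ satisfies $\mathfrak{a}+I_{k}+(c)=B$. Modulo $I_{k}$, the isometry $E_{e_{i},-t_{i}y_{0}}$ replaces $a_{i}$ by $a_{i}+t_{i}c$ and changes nothing else. Choose $t_{1},\ldots,t_{k}$ by applying Lemma \ref{lem:avoid} in $B/I_{k}$. A prime containing $I_{k}$ and the new $a_{i}$ would contain $c$, hence the old $a_{i}$, which is impossible.

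2) \emph{We may assume that $\mathfrak{a}=B$.} Suppose that $\mathfrak{a}+I_{j}=B$ for some $j\geq1$. For $y=a_{j}'\sum_{i\neq j}t_{i}e_{i}$, the isometry $E_{e_{j},y}$ has the effect
\[
a_{i}\mapsto a_{i}+t_{i}(a_{j}')^{2}\quad(i\neq j),\qquad a_{j}\mapsto a_{j}-a_{j}'\sum_{i\neq j}t_{i}a_{i}'.
\]
Since $k-1>\dim B$, we can choose the $t_{i}$ by applying Lemma \ref{lem:avoid} in $B/I_{j-1}$ with $c=(a_{j}')^{2}$. A prime containing $I_{j-1}$ and the new $a_{i}$ would then contain $a_{j}'$, hence $I_{j}$ and the old $a_{i}$. So the new vector satisfies $\mathfrak{a}+I_{j-1}=B$, and we conclude by descending induction on $j$.

3) \emph{We may assume that $a_{1}=1$.} For $i\neq j$, the isometry $E_{e_{j}',te_{i}}$ adds $ta_{j}$ to $a_{i}$ and preserves $a_{l}$ for $l\neq i$. By Lemma \ref{lem:avoid} with $c=a_{1}$, we can first arrange that $a_{2},\ldots,a_{k}$ generate $B$. We then add multiples of these elements to $a_{1}$.

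Now $x=e_{1}+y+a_{1}'e_{1}'$ with $y\in H_{1}^{\perp}$. The equation $q(x)=0$ gives $a_{1}'=-q(y)$, so that $x=E_{e_{1}',y}(e_{1})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:isotropic}}

Observe first that if a ring is complete with respect to an ideal $I$, then unimodular isotropic vectors modulo $I$ can be lifted. Indeed, any lift $x$ is unimodular, so there exists $y$ with $b(x,y)=1$. By Hensel's lemma, the polynomial $q(x+ty)=q(x)+t+t^{2}q(y)$ has a root $t\in I$. Applying this to the nilradical, we may assume that $A$ is reduced. We argue by induction on $d$.

The total ring of fractions of $A$ is a finite product of fields. So there exists a non-zero-divisor $g\in A$ such that $q$ splits off $k=d+1$ hyperbolic planes $H_{1},\ldots,H_{k}$ over $A_{g}=A[1/g]$. If $g$ is a unit, which is always the case when $d=0$, we are done. Otherwise $A/gA$ has dimension at most $d-1$. By the induction hypothesis and the observation above, there exists a unimodular isotropic vector $\hat{x}\in\hat{A}^{n}$, where $\hat{A}$ is the $g$-adic completion of $A$.

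The ring $\hat{A}$ is Noetherian of dimension at most $d$, and $g$ is a non-zero-divisor contained in all its maximal ideals. Hence $B=\hat{A}[1/g]$ has dimension at most $d-1=k-2$. Lemma \ref{lem:transitive} gives an equality
\begin{equation}\label{eq:word}
\hat{x}=E_{u_{1},y_{1}}\circ\cdots\circ E_{u_{r},y_{r}}(e_{1})\quad\text{in }B^{n},
\end{equation}
where $u_{s}\in\{e_{i_{s}},e_{i_{s}}'\}$ and $y_{s}\in H_{i_{s}}^{\perp}\otimes_{A_{g}}B$.

Make $B$ a topological ring by taking the subgroups $g^{\nu}\hat{A}$ as a basis of neighborhoods of $0$. The image of $A_{g}$ is dense in $B$. Since $H_{i}^{\perp}$ is a direct summand of $A_{g}^{n}$, its image is dense in $H_{i}^{\perp}\otimes B$. The right-hand side of \eqref{eq:word} is a polynomial function of the $y_{s}$. Replacing each $y_{s}$ by a sufficiently close element of $H_{i_{s}}^{\perp}$, we therefore obtain a unimodular isotropic vector $x\in A_{g}^{n}$ whose image in $B^{n}$ lies in $\hat{x}+g\hat{A}^{n}$.

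As $A/g^{\nu}A=\hat{A}/g^{\nu}\hat{A}$ for all $\nu$, an element of $A_{g}$ whose image lies in $\hat{A}$ belongs to $A$. Thus $x\in A^{n}$ and $q(x)=0$. The vector $x$ is nonzero at the primes not containing $g$ by construction, and at the other primes because it is congruent to $\hat{x}$ modulo $g$. \qed

\section{Positive regular functions}

\subsection{A local-global principle}

\begin{thm}\label{thm:units}
Let $A$ be a Noetherian ring of dimension at most $d$ with bounded inversion, and let $N$ be a power of two such that $3N>4d$. Let $f\in A$ be a unit which is a sum of $N$ squares in $\kappa(\fp)$ for every prime $\fp$. Then $f\in G_{N}(A)$. In particular, $f$ is a sum of $N$ squares in $A$.
\end{thm}

\begin{cor}\label{cor:positive}
Let $X$ be a real algebraic variety of dimension $d$ and let $f$ be a regular function which is positive at every point of $X$. Then $f$ is a sum of $2^{d}$ squares of regular functions. More precisely, there exists a square matrix $T$ of size $2^{d}$ with regular entries such that ${}^{t}T\,T=fI_{2^{d}}$.
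\end{cor}
\begin{proof}
By the Positivstellensatz \cite[\S4.4]{BCR}, the unit $f$ is a sum of squares in $\Reg(X)$. The residue fields of $\Reg(X)$ have transcendence degree at most $d$ over $R$, so $f$ is a sum of $2^{d}$ squares in each of them by Theorem \ref{thm:Pfister}. Since $3\cdot2^{d}>4d$, Theorem \ref{thm:units} applies.
\end{proof}

The proof of Theorem \ref{thm:units} requires one more lemma. For a power of two $N$, we put
\[
m(N)=N\quad\text{if }N\leq8,\qquad m(N)=7N/8\quad\text{if }N\geq16.
\]
The integer $2m(N)-N$ equals $N$ in the first case and $3N/4$ in the second. So the hypothesis $3N>4d$ implies that
\begin{equation}\label{eq:range}
m(N)\geq2m(N)-N\geq d+1.
\end{equation}

\begin{lem}\label{lem:spare}
Let $A$ be a ring with bounded inversion and let $w\in A^{m(N)}$ be unimodular. Then $|w|^{2}\in G_{N}(A)$.
\end{lem}
\begin{proof}
The element $s=|w|^{2}$ is a unit, so the assertion is clear for $N\leq8$. Let $N=8r\geq16$, so that $w$ has $7r$ coordinates. Since $1+s$ is a unit, we can write
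\[
s=|\lambda w|^{2}+c^{2},\qquad\text{where }\lambda=\frac{1-s}{1+s}\text{ and }c=\frac{2s}{1+s}\in A^{\times}.
\]
Repeated use of $1=(3/5)^{2}+(4/5)^{2}$ gives nonzero rational numbers $\rho_{1},\ldots,\rho_{r}$ with $\sum\rho_{j}^{2}=1$. Cut $\lambda w$ into blocks $w_{1},\ldots,w_{r}\in A^{7}$ and put $s_{j}=|w_{j}|^{2}+(\rho_{j}c)^{2}$. Then $s=s_{1}+\cdots+s_{r}$.

Every sum of a nonempty subfamily of the $s_{j}$ is the square of a unit plus a sum of squares, hence is a unit. In particular each $s_{j}$ is a unit and a sum of eight squares, so it belongs to $G_{8}(A)$. Adding the $s_{j}$ in pairs, then adding these sums in pairs, and so on, we deduce from Lemma \ref{lem:doubling} that $s\in G_{8r}(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}]
Let $m=m(N)$ and $q=m\langle1\rangle\perp m\langle-f\rangle$. Over each field $\kappa(\fp)$, the form $N\langle1\rangle\perp N\langle-f\rangle$ is hyperbolic by Theorem \ref{thm:Pfister}, and $q$ is its restriction to a subspace of codimension $2(N-m)$. Intersecting this subspace with a totally isotropic subspace of dimension $N$, we see that $q$ has Witt index at least $2m-N$ over $\kappa(\fp)$.

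By \eqref{eq:range} and Proposition \ref{prop:isotropic}, there exists a unimodular vector $(v,w)\in A^{m}\times A^{m}$ such that $|v|^{2}=f|w|^{2}$. The maximal ideals of $A$ are real and $f$ is a unit. So if one of the vectors $v$, $w$ vanished modulo a maximal ideal, the other would vanish too. Hence both are unimodular, and Lemma \ref{lem:spare} shows that $f=|v|^{2}/|w|^{2}$ belongs to $G_{N}(A)$.
\end{proof}

\subsection{Arbitrary numbers of squares}

\begin{thm}\label{thm:multiples}
Let $A$ and $N$ be as in Theorem \ref{thm:units} and let $r\geq1$. A unit $f\in A$ which is a sum of $rN$ squares in every residue field of $A$ is a sum of $rN$ squares in $A$.
\end{thm}
\begin{proof}
Over a residue field $\kappa$, write $f=f_{1}+\cdots+f_{r}$, where each $f_{j}$ is a sum of $N$ squares. By Theorem \ref{thm:Pfister} there are square matrices $T_{j}$ with ${}^{t}T_{j}T_{j}=f_{j}I_{N}$, where we take $T_{j}=0$ if $f_{j}=0$. Together they define an isometric embedding of $N\langle f\rangle$ into $rN\langle1\rangle$. So with $m=m(N)$, the form $rN\langle1\rangle\perp m\langle-f\rangle$ has Witt index at least $m\geq d+1$ over $\kappa$.

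Proposition \ref{prop:isotropic} gives a unimodular $(v,w)\in A^{rN}\times A^{m}$ with $|v|^{2}=f|w|^{2}$. As in the previous proof, $w$ is unimodular, so $s=|w|^{2}$ belongs to $G_{N}(A)\subset G_{rN}(A)$. If ${}^{t}S\,S=sI_{rN}$, then $f=|s^{-1}Sv|^{2}$.
\end{proof}

\begin{cor}\label{cor:length}
Let $X$ be an irreducible nonsingular real algebraic variety of dimension $d\geq1$. A positive regular function on $X$ which is a sum of $\ell$ squares of rational functions is a sum of fewer than $\ell+8d/3$ squares of regular functions.
\end{cor}
\begin{proof}
By Lemma \ref{lem:special}, the function is a sum of $\ell$ squares in every residue field of $\Reg(X)$. The least power of two $N$ with $3N>4d$ satisfies $N\leq8d/3$. Apply Theorem \ref{thm:multiples} with $r=\lceil\ell/N\rceil$.
\end{proof}

\section{Nonnegative regular functions on nonsingular varieties}

\begin{thm}\label{thm:nonneg}
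Let $A$ be a regular domain of dimension at most $d$ with bounded inversion, and let $N$ be a power of two such that $3N>4d$. Let $f\in A\setminus\{0\}$ be a sum of $N$ squares in the fraction field $K$ of $A$. Then there exist a possibly empty closed subset $Z\subset V(f)$, of codimension at least $3$ in $\operatorname{Spec}A$, and elements $h,p_{1},\ldots,p_{N}\in A$ such that
\[
h^{2}f=p_{1}^{2}+\cdots+p_{N}^{2}
\]
and every real prime containing $h$ belongs to $Z$.
\end{thm}

\begin{cor}\label{cor:nonneg}
Let $X$ be an irreducible nonsingular real algebraic variety of dimension $d$ and let $f$ be a nonnegative regular function on $X$. Then $h^{2}f$ is a sum of $2^{d}$ squares of regular functions, for some regular function $h$ whose zero set is contained in that of $f$ and has codimension at least $3$ in $X$. If $X=R^{d}$ and $f$ is a polynomial, all these functions can be taken to be polynomials.
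\end{cor}
\begin{proof}
By Artin's theorem \cite[\S6.1]{BCR} and Theorem \ref{thm:Pfister}, $f$ is a sum of $2^{d}$ squares of rational functions. If $f\neq0$, we apply Theorem \ref{thm:nonneg} to $A=\Reg(X)$. For the last assertion, multiply by the square of a common denominator without real zeros.
\end{proof}

\begin{cor}
Every nonnegative regular function on an irreducible nonsingular real algebraic surface is a sum of four squares of regular functions.
\end{cor}

The number four is optimal for the plane by \cite{CEP71}. The rest of this section contains the proof of Theorem \ref{thm:nonneg}, whose notation we keep.

\subsection{A reflexive lattice}

Consider the symmetric bilinear form $\beta(x,y)=f^{-1}\sum x_{i}y_{i}$ on $K^{N}$. By Theorem \ref{thm:Pfister}, it is isometric to the standard one. In particular, $\beta(x,x)$ is a sum of $N$ squares in $K$ for every $x\in K^{N}$.

\begin{lem}\label{lem:lattice}
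There exist a submodule $\Lambda\subset A^{N}$ and a closed subset $Z\subset V(f)$ of codimension at least $3$ in $\operatorname{Spec}A$ with the following properties:

a) The form $\beta$ takes its values in $A$ on $\Lambda$.

b) For every prime $\fp\notin Z$, the module $\Lambda_{\fp}$ is free of rank $N$ and $\beta$ has invertible discriminant on it.

c) If moreover $\fp$ is real, then $\beta$ is anisotropic on $\Lambda\otimes\kappa(\fp)$.
\end{lem}
\begin{proof}
Let $\fq$ be a prime of height one, let $t$ be a uniformizer of $A_{\fq}$ and let $e$ be the valuation of $f$. We first choose a lattice $L(\fq)\subset A_{\fq}^{N}$ on which $\beta$ is integral with invertible discriminant.

If $e$ is even, we take $L(\fq)=t^{e/2}A_{\fq}^{N}$. If $e$ is odd, Springer's first residue homomorphism \cite[Chapter VI]{Lam} maps the Witt class of $N\langle f\rangle$ to zero. Since $N\langle f\rangle\simeq N\langle1\rangle$ over $K$, the form $N\langle1\rangle$ is hyperbolic over $\kappa(\fq)$. Let $L_{0}\subset A_{\fq}^{N}$ be the inverse image of a totally isotropic subspace of dimension $N/2$ of $\kappa(\fq)^{N}$. The standard bilinear form is divisible by $t$ on $L_{0}$, and its discriminant on $L_{0}$ has valuation $N$. So we can take $L(\fq)=t^{(e-1)/2}L_{0}$.

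We have $L(\fq)=A_{\fq}^{N}$ whenever $f\notin\fq$. Hence $\Lambda=\bigcap_{\fq}L(\fq)$ is a reflexive submodule of $A^{N}$ with $\Lambda_{\fq}=L(\fq)$ for all $\fq$ \cite[\S4]{Bo}, and it contains $fA^{N}$. Property a) holds because $A$ is normal.

Let $Z$ be the closed set where $\Lambda$ is not locally free. It is contained in $V(f)$. It has codimension at least $3$, because reflexive modules over regular local rings of dimension at most $2$ are free. For $\fp\notin Z$, the discriminant of $\beta$ on $\Lambda_{\fp}$ lies in no prime of height one of $A_{\fp}$, so it is a unit. This proves b).

Suppose that $\fp\notin Z$ and that $\beta$ is isotropic on $\Lambda\otimes\kappa(\fp)$. Being nondegenerate, it then represents $-1$. So there exists $x\in\Lambda_{\fp}$ such that $\beta(x,x)$ is a unit with class $-1$. This unit is a sum of squares in $K$, and Lemma \ref{lem:special} shows that $\fp$ is not real. This proves c).
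\end{proof}

\subsection{Proof of Theorem \ref{thm:nonneg}}

Note that $K$ is formally real, by Lemma \ref{lem:special} applied to $-1$ at a maximal ideal. Let $\Lambda$ and $Z$ be as in Lemma \ref{lem:lattice}. Choose generators $g_{1},\ldots,g_{s}$ of the ideal of $Z$, and put $g=\sum g_{i}^{2}\neq0$ and $A'=(A[1/g])_{r}\subset K$. The ring $A'$ is a regular domain of dimension at most $d$ with bounded inversion, and its spectrum does not meet $Z$.

The $A'$-module $\Lambda\otimes A'\subset(A')^{N}$ is thus projective of rank $N>d$. By Serre's splitting theorem \cite{Se58}, it contains a unimodular element $v$. The maximal ideals of $A'$ are real, so property c) shows that $u=\beta(v,v)$ is a unit of $A'$. By the definition of $\beta$, we have
\[
|v|^{2}=uf.
\]

The unit $u$ is a sum of $N$ squares in $K$, hence in every residue field of $A'$ by Lemma \ref{lem:special}. Theorem \ref{thm:units} provides a matrix $T$ over $A'$ with ${}^{t}T\,T=uI_{N}$. Then $f=|u^{-1}Tv|^{2}$ is a sum of $N$ squares in $A'$.

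The coordinates of $u^{-1}Tv$ have a common denominator of the form $h=g^{\mu}(g^{2\nu}+\sum a_{j}^{2})$, with $a_{j}\in A$. A real prime containing $h$ contains $g$, hence all the $g_{i}$, and so belongs to $Z$. \qed

\section{Complements}

\subsection{Homogeneous polynomials}

\begin{prop}
Let $F$ be a nonzero nonnegative form in $n+1$ variables over $R$. Then there exists a form $H$ such that $H^{2}F$ is a sum of $2^{n}$ squares of forms, and such that the zero set of $H$ in $\mathbb{P}^{n}(R)$ is contained in that of $F$ and has codimension at least $3$. In particular, $H$ has no nontrivial real zero if $F$ is positive definite or if $n\leq2$.
\end{prop}
\begin{proof}
Let $2e$ be the degree of $F$. Apply Corollary \ref{cor:nonneg} to the regular function $F/|x|^{2e}$ on $\mathbb{P}^{n}(R)$. After clearing denominators, we get $H^{2}F=|x|^{2e}|P|^{2}$, where $H$ has the required zero set and $P$ is a vector of $2^{n}$ forms of the same degree. The Clifford algebra on $n$ generators, acting on itself, provides anticommuting skew-symmetric matrices $J_{1},\ldots,J_{n}$ of size $2^{n}$ with $J_{i}^{2}=-I$. The matrix $S=x_{0}I+\sum x_{i}J_{i}$ satisfies ${}^{t}S\,S=|x|^{2}I$, so that $H^{2}F=|S^{e}P|^{2}$.
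\end{proof}

\subsection{Rational coefficients}

For $n\geq2$, every nonnegative polynomial in $\mathbb{Q}[x_{1},\ldots,x_{n}]$ is a sum of $2^{n+1}$ squares in $\mathbb{Q}(x_{1},\ldots,x_{n})$ \cite{CTJ91,Ja16}. Every point of $\mathbb{R}^{n}$ defines a real prime of $\mathbb{Q}[x_{1},\ldots,x_{n}]_{r}$. Applying Theorem \ref{thm:nonneg} to this ring, we obtain:

\begin{prop}
Let $n\geq2$ and let $f\in\mathbb{Q}[x_{1},\ldots,x_{n}]$ be nonnegative on $\mathbb{R}^{n}$. Then $h^{2}f$ is a sum of $2^{n+1}$ squares in $\mathbb{Q}[x_{1},\ldots,x_{n}]$, for some $h\in\mathbb{Q}[x_{1},\ldots,x_{n}]$ whose real zero set is contained in that of $f$ and has codimension at least $3$ in $\mathbb{R}^{n}$.
\end{prop}

\subsection{Limits of the results}

\begin{example}\label{ex:Motzkin}
The following classical argument shows that the codimension in Corollary \ref{cor:nonneg} cannot be increased. The Motzkin form
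\[
f=x_{1}^{4}x_{2}^{2}+x_{1}^{2}x_{2}^{4}+x_{3}^{6}-3x_{1}^{2}x_{2}^{2}x_{3}^{2}
\]
is nonnegative on $\mathbb{R}^{n}$, $n\geq3$, but is not a sum of squares of polynomials. Suppose that $h^{2}f$ is such a sum and that $h(0,0,0,a)\neq0$ for some $a\in\mathbb{R}^{n-3}$. Setting the last $n-3$ variables equal to $a$ and taking terms of lowest degree would express $f$ as a sum of squares. So $h$ vanishes on $\{x_{1}=x_{2}=x_{3}=0\}$.
\end{example}

\begin{example}
Some relation between $N$ and $d$ is needed in Theorem \ref{thm:units}. Let $X\subset\mathbb{R}^{2}$ be the curve $y(x^{2}+y^{2})=x^{4}$, parametrized by $x=t(1+t^{2})$, $y=tx$. We have $x^{2}\mathbb{R}[t]\subset\mathbb{R}[X]$. The positive polynomial $p=1+2((1+t^{2})^{3}-1)^{3}$ is congruent to $1$ modulo $t^{2}$ and to $-1$ modulo $(1+t^{2})^{2}$. So $f=p^{2}$ is a positive element of $\mathbb{R}[X]$, and it is a square in every residue field of $\Reg(X)$. But $p$ takes different values at the points $t=0$ and $t=i$ lying over the origin. Hence $\pm p\notin\Reg(X)$, and $f$ is not a square in $\Reg(X)$.
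\end{example}

\begin{question}\label{qu:exact}
Let $f\in\mathbb{R}[x_{1},\ldots,x_{n}]$ be strictly positive on $\mathbb{R}^{n}$ and a sum of $\ell$ squares of rational functions, where $\ell$ is arbitrary. Is $f$ a sum of $\ell$ squares of regular functions?
\end{question}

\end{document}
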